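\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}

\def\R{\mathbb{R}}\def\C{\mathbb{C}}\def\Z{\mathbb{Z}}\def\Q{\mathbb{Q}}
\def\A{\mathbb{A}}\def\D{\mathbb{D}}\def\F{\mathbb{F}}\def\h{\mathfrak{h}}
\def\GL{{\rm GL}}\def\PGL{{\rm PGL}}\def\GSO{{\rm GSO}}
\def\Hom{{\rm Hom}}\def\Ind{{\rm Ind}}\def\Tr{{\rm Tr}}\def\sgn{{\rm sgn}}
\def\M{\mathcal{M}}\def\K{\mathcal{K}}\def\Sch{\mathcal{S}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{rem}[equation]{Remark}

\begin{document}

\title[Darmon points over Salem fields]{Algebraicity of archimedean Darmon points over Salem fields}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let $E$ be a modular elliptic curve over a number field $F$ with a real place $w$, and let $K$ be a quadratic extension of $F$ in which $w$ becomes complex. The curve $E$ gives rise to harmonic forms $\tilde\omega$, holomorphic in the variable at $w$, on a quaternionic locally symmetric space $Y$. A ring class character $\chi$ of $K$ gives rise to a null-homologous cycle $\Delta_\chi$ on $Y$. The archimedean Darmon point is the integral
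\begin{equation}\label{eqn:darmon}
P_\chi(\omega)\ :=\ \int_C\tilde\omega,\qquad \partial C=\Delta_\chi,
\end{equation}
taken modulo the periods of $\tilde\omega$. The construction is due to Darmon \cite{darmon} and G\"artner \cite{gartner} for totally real $F$, and to Guitart, Masdeu and \c{S}eng\"un \cite{gms} in general. The conjectures of \cite[\S1.2]{gms} predict that {\it the complex torus defined by the periods is isogenous to $E(\C)$, and $P_\chi(\omega)$ is a global point in the $\chi$-eigenspace.}

When $F$ has a complex place, $Y$ has hyperbolic $3$-space among its local factors. It is not a Shimura variety, and no modular parametrization is available to explain why (\ref{eqn:darmon}) should be algebraic. The evidence in \cite{gms} is numerical. As far as we know, no archimedean Darmon point of infinite order over such a field has been proved to be algebraic.

For the $p$-adic analogues more is known. Bertolini and Darmon \cite{bd} proved algebraicity for genus characters of real quadratic fields, and this was extended in \cite{mok,lv,lmh}. Venkat \cite{venkat} studies the corresponding Selmer classes for base change Bianchi forms. These proofs vary the weight in a $p$-adic family, a device which has no archimedean counterpart.

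\medskip

We call $F$ a {\it Salem field} if it is a quadratic extension of a totally real field $k\neq\Q$ and has exactly two real places $w,w'$. Examples are $\Q(\sqrt[4]{2})$ and the field generated by any Salem number. Let $E$ be a modular elliptic curve over $k$, and let $K/F$ be complex at $w$ and split at $w'$. Let $\chi$ be the genus character of $K$ attached to a pair $(\chi_1,\chi_2)$ of quadratic characters of $F$, with $\chi_2$ totally even, and suppose $L(E/F,\chi_2,1)\ne0$. Assume that the quaternion algebra prescribed by the local root numbers descends to $k$; under the Heegner hypothesis it is $M_2(F)$. We prove the following.
\begin{enumerate}
\item The complex torus defined by the periods is isogenous to $E(\C)$. See Theorem~\ref{thm:lattice}.
\smallskip
\item Up to torsion, $P_\chi(\omega)$ is a global point on which the Galois group of $F$ acts by $\chi_1$. See Theorem~\ref{thm:main}(i).
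\smallskip
\item It has infinite order for some $\omega$ if and only if $L'(E/K,\chi,1)\neq0$. See Theorem~\ref{thm:main}(ii).
\end{enumerate}
The choice $\chi_2=1$ is allowed, and gives the trace of the Darmon points to $K$ when $L(E/F,1)\ne0$. Corollary~\ref{cor:many} shows that points of infinite order occur for infinitely many $K$. We do not treat general ring class characters, or curves which do not come from $k$.

\medskip

We never evaluate (\ref{eqn:darmon}). After the preliminaries of Section~\ref{sec:coh}, we show in Section~\ref{sec:theta} that such an integral is determined, modulo $\Q$, by a theta series attached to the boundary of the chain. Integrals of Kudla--Millson forms over chains were studied by Funke and Kudla \cite{fk}, and two theta integrals with the same non-holomorphic part are compared in \cite{bfil}. In Section~\ref{sec:toric} we find the same boundary series on the square of a Shimura curve over $k$. The reason is that a dihedral representation can be induced from several quadratic extensions. This coincidence goes back to Hecke \cite{hecke}. Shintani \cite{shintani} applied it to Stark units, and Darmon, Rotger and Zhao \cite{drz} used it to relate $L$-functions of $\Q$-curves to Heegner points, which they conjectured to agree with Darmon's points. Section~\ref{sec:main} draws the conclusions.

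\section{Cohomological preliminaries}\label{sec:coh}

Let $F/k$ be a Salem field, with quadratic character $\eta$, and put $d=[k:\Q]\geq2$. Let $v_0$ be the place of $k$ below $w$ and $w'$. Fix an embedding $\bar k\subset\C$ inducing $w$. We write $\A$ for the adeles of $k$, and a hat denotes finite adeles. Quadratic characters are allowed to be trivial.

Let $E/k$ be an elliptic curve attached to a cuspidal representation $\pi$ of $\PGL_2(\A)$, and let $\Pi$ be the base change of $\pi$ to $F$. Since $v_0$ splits and $\pi_{v_0}$ is a discrete series, $\pi$ is not induced from $F$, so $\Pi$ is cuspidal.

\subsection{Periods}
Let $B$ be a quaternion algebra over $F$ which is split at infinity and descends to $k$. Put $G=B^\times/F^\times$ and $\h=\C\setminus\R$, and let $\mathbb H_3$ be hyperbolic $3$-space. Consider
$$
Y=G(F)\backslash\big(\h\times\h\times\mathbb H_3^{d-1}\big)\times G(\hat F)/U,
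$$
where the first two factors belong to $w$ and $w'$. Levels will always be sufficiently small, and cohomology is taken in the limit over them.

Let $H(\Pi)\subset H^{d+1}(Y,\Q)$ be the part with the Hecke eigenvalues of $\Pi$. We identify its elements with their cuspidal harmonic representatives. Complex conjugation in the two factors $\h$ gives involutions $\iota,\iota'$, with eigenspaces
$$
H(\Pi)=H^{++}\oplus H^{+-}\oplus H^{-+}\oplus H^{--}.
$$
Each summand is a $\Q$-model of the finite part of the Jacquet--Langlands transfer $\Pi^B$, and is zero if there is no transfer; see \cite{harder}.

Let $J$ be the complex structure of the first factor, acting by $i(r-s)$ on forms of type $(r,s)$ in that variable. It anticommutes with $\iota$ and commutes with $\iota'$ and $G(\hat F)$. If $\Pi^B$ exists, Schur's lemma gives $c(\Pi)\in\R^\times/\Q^\times$ with
\begin{equation}\label{eqn:c}
JH^{-+}=c(\Pi)\,H^{++}.
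\end{equation}
For $0\ne\omega\in H^{-+}$, the form $\tilde\omega=\omega-iJ\omega$ is holomorphic at $w$, and its periods span $\Q+\Q\,ic(\Pi)$.

Similarly, $H^1(E(\C),\Q)$ has a basis of invariant forms $e^\pm$ on which complex conjugation acts by $\pm1$, and $Je^-=c(E)e^+$ for some $c(E)\in\R^\times$. Integration of $e^--iJe^-$ gives an isomorphism
\begin{equation}\label{eqn:unif}
E(\C)\otimes\Q\ \simeq\ \C/(\Q+\Q\,ic(E)).
\end{equation}
Thus $c(\Pi)=c(E)$ in $\R^\times/\Q^\times$ implies the conjectured isogeny.

\subsection{Cycles}
By a {\it genus pair} we mean a pair $(\chi_1,\chi_2)$ of quadratic characters of $F$ such that $\chi_2$ is even at $w$ and $w'$, $\chi_1$ is even at $w'$, and the field $K$ cut out by $\chi_1\chi_2$ is not Galois over $k$. The pair is {\it odd} or {\it even} according to the sign of $\chi_1$ at $w$. In the odd case the condition on $K$ is automatic. Put
$$
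\chi=\chi_1\circ N_{K/F}=\chi_2\circ N_{K/F}.
$$

Suppose $K\subset B$, and let $T=K^\times/F^\times$. At an infinite place which splits in $K$, take the axis of $T$; in $\h$ it consists of two geodesics. In the odd case take one of the two fixed points at $w$. The product $\F$ of these is an orbit of $T(F_\infty)$, and we give it an invariant orientation. Let $\Delta_\chi$ be the image in $Y$ of the compact manifold
$$
T(F)\backslash\F\times T(\hat F)/U_T,\qquad U_T=U\cap T(\hat F),
$$
weighted by ${\rm vol}(U_T)\chi$. Haar measures on finite adelic tori will be $\Q$-valued on compact open sets. The cycle $\Delta_\chi$ has dimension $d$ in the odd case and $d+1$ in the even case. It is invariant under $\iota'$, and in the even case also under $\iota$.

\begin{lemma}\label{lem:bounds}
In the odd case, $\Delta_\chi$ is the boundary of a rational chain $C$.
\end{lemma}

\begin{proof}
Cuspidal and Eisenstein classes occur only in degrees at least $d+1$. Hence $H^d(Y,\C)$ is spanned, on each component, by invariant forms; use Matsushima's formula if $Y$ is compact and \cite{harder} otherwise. These forms are sums of products of volume forms of the factors, so they vanish on $\F$.
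\end{proof}

In the odd case we therefore have a $\Q$-linear map
$$
\lambda:H(\Pi)\longrightarrow\R/\Q,\qquad\lambda(\omega)=\int_C\omega .
$$
It is independent of $C$ and transforms under $T(\hat F)$ by $\chi$. For $\omega\in H^{-+}$, formula (\ref{eqn:darmon}) defines $P_\chi(\omega)\in\C/(\Q+\Q\,ic(\Pi))$. In the setting of \cite{gms}, with the sign $+$ at $w'$, the $\chi$-weighted sum of the Darmon points of an order is a rational multiple of $P_\chi(\omega)$, where $\omega$ is a translate of the newform.

\subsection{Root numbers}
The next theorem collects results of Tunnell \cite{tunnell}, Saito \cite{saito}, Waldspurger \cite{wald} and Prasad \cite{prasad}. We write $\epsilon(\mathcal B)=\pm1$ for the invariant of a local quaternion algebra.

\begin{thm}\label{thm:local}
Let $\sigma$ be a generic irreducible representation of $\PGL_2$ over a $p$-adic field $\mathcal F$. Let $\mathcal E/\mathcal F$ be a quadratic \'etale algebra with character $\eta_{\mathcal E}$, and let $\kappa$ be a character of $\mathcal E^\times/\mathcal F^\times$.
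\begin{enumerate}
\item[(i)] There is exactly one quaternion algebra $\mathcal B\supset\mathcal E$ with $\Hom_{\mathcal E^\times}(\sigma^{\mathcal B},\kappa)\neq0$. It is given by $\epsilon(\mathcal B)=\epsilon(\frac12,\sigma\times\Ind\,\kappa)\,\eta_{\mathcal E}(-1)$, and the space is then a line.
\item[(ii)] If $\kappa=1$, the nontrivial coset of $\mathcal E^\times$ in its normalizer acts on this line by $\epsilon(\mathcal B)\epsilon(\frac12,\sigma)$.
\end{enumerate}
Globally, the $\kappa$-period of a cuspidal representation $\sigma^{\mathcal B}$ is nonzero if and only if all the local spaces are nonzero and $L(\frac12,\sigma\times\Ind\,\kappa)\ne0$.
\end{thm}

At an infinite place where the torus splits, the local functional is the Hecke integral, which does not vanish on the cohomological vector of the appropriate sign. So the last assertion also tells us when a closed toric cycle, such as $\Delta_\chi$ in the even case, pairs nontrivially with cohomology.

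For a place $\mathfrak P$ of $F$ put $\epsilon_{\mathfrak P}(\chi_i)=\epsilon(\frac12,\Pi_{\mathfrak P}\otimes\chi_i)\,\chi_{i,\mathfrak P}(-1)$. This is $1$ at a prime of good reduction, and $-\chi_{i,\mathfrak P}(-1)$ at each of the $d+1$ infinite places. The product over all places is the root number of $\Pi\otimes\chi_i$. By Theorem~\ref{thm:local}, the algebra $B$ is the right one for $\chi$ when
\begin{equation}\label{eqn:H}
\epsilon(B_{\mathfrak P})=\epsilon_{\mathfrak P}(\chi_1)\,\epsilon_{\mathfrak P}(\chi_2)\quad\text{for all finite }\mathfrak P.
\end{equation}

\begin{prop}\label{prop:signs}
Let the pair be odd. Then $\lambda=0$ unless (\ref{eqn:H}) holds. It always vanishes on $H^{+-}$ and $H^{--}$. If $\Pi\otimes\chi_2$ has root number $1$, it also vanishes on $H^{++}$.
\end{prop}

\begin{proof}
Composing $\lambda$ with $\Q$-linear maps $\R/\Q\to\Q$ gives $\chi$-equivariant functionals, so the first claim follows from Theorem~\ref{thm:local}(i). The second holds because $\iota'$ preserves $\Delta_\chi$.

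Let $j\in B^\times$ induce the nontrivial automorphism of $K/F$. Apply Theorem~\ref{thm:local}(ii) to $\Pi\otimes\chi_2$ at every finite place. Since $B$ and $\chi_2$ are trivial at infinity, we get $\lambda(j_f\omega)=(-1)^{d+1}\lambda(\omega)$. On the other hand, $j$ exchanges the two fixed points at $w$ and reverses the $d$ axes. Hence $\lambda(j_f\omega)=(-1)^d\lambda(\iota\omega)$. So $\lambda(\iota\omega)=-\lambda(\omega)$.
\end{proof}

\subsection{Shimura curves}
Let $B'$ be a quaternion algebra over $k$ for which $v_0$ is the only split infinite place. Let $X/k$ be the Shimura curve of $B'^\times/k^\times$; it is projective, as $d\ge2$. Complex conjugation on $X(\C)$ is induced by that of $\h$ \cite{ms}. Let $H_X^\pm$ be its eigenspaces on the $\pi$-part of $H^1(X,\Q)$. We need the following consequences of the work of Shimura, Faltings and Yuan--Zhang--Zhang; see \cite[Chapters 1 and 3]{yzz}.

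\begin{thm}\label{thm:curve}
{\rm (i)} $H_X^\pm=\{g^*e^\pm:g\in\Hom_k({\rm Jac}\,X,E)\otimes\Q\}$. In particular $JH_X^-=c(E)H_X^+$.

{\rm (ii)} Let $K_1\subset B'$ be a CM extension of $k$, and $\kappa$ a ring class character of $K_1$ with $\kappa^2\neq1$. The CM divisor $Z$ weighted by $\kappa$ has degree zero on each component, and ${\rm Gal}(\bar k/K_1)$ acts on it by $\kappa^{\pm1}$. We have $g(Z)\ne0$ for some $g$ if and only if $B'$ satisfies the condition of Theorem~\ref{thm:local}(i) at every finite place and $L'(E/K_1,\kappa,1)\neq0$.
\end{thm}

\section{Theta integrals on $\GSO(4)$}\label{sec:theta}

Let $(V,Q)$ be a four-dimensional quadratic space over $k$, of signature $(2,2)$ at $v_0$ and $(3,1)$ or $(4,0)$ at the other infinite places. Let $n$ be the sum of the negative indices. Put $H=\GSO(V)$, with similitude character $\nu$. A superscript $\natural$ will denote the invertible elements which are positive at all real places not above $v_0$.

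Let $\D$ be the space of pairs $(e,z)$, where $e=\pm1$ and $z=(z_v)$ is a family of oriented maximal negative subspaces. Here negativity refers to $eQ$ at $v_0$ and to $Q$ elsewhere, and a definite place contributes one point. The group $H(k_\infty)$ acts transitively on $\D$, and the factor at $v_0$ is $\h\times\h$. Put
$$
Y_V=H(k)\backslash\D\times H(\hat k)/U .
$$

\subsection{The theta kernel}
A vector $x\in V_\infty$ defines by projection a section $s_x$ of the tautological bundle of rank $n$ on $\D$. For $u\in k_\infty^\natural$, let $\varphi(x,u)\exp(-2\pi\Tr\,uQ(x))$ be the Kudla--Millson form \cite{km} of $(V,uQ)$ on the part $e=\sgn\,u_{v_0}$ of $\D$, and zero on the other part. It has weight two at each place. Suitably normalized, $\varphi(x,u)$ is the pullback by $s_x$ of the Gaussian Thom form of Mathai and Quillen for the metric $-uQ$ \cite{bran1}. Scaling the section gives
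\begin{equation}\label{eqn:trans}
u_v\frac{\partial}{\partial u_v}\varphi(x,u)=d\psi_v(x,u).
\end{equation}
Here $\psi_v$ is obtained from $\varphi$ by lowering the degree of the factor at $v$ by one, and $\psi_v(0,u)=0$. All these forms are equivariant for the action $h(x,u)=(hx,\nu(h)^{-1}u)$ of $H(k_\infty)$.

Let $\phi\in\Sch(\hat V\times\hat k^\times)$ be a $\Q$-valued Schwartz function, and let $\Xi$ be $\varphi$ or one of its relatives. For $a\in\hat k^\times$ and $\tau$ in a product of $d$ upper half planes, with imaginary part $y$, put
$$
\theta_a(\tau;\phi,\Xi)=\sum_{(x,u)}\phi\big(h^{-1}x,\nu(h)ua^{-1}\big)\,\Xi(x,yu)\,e^{2\pi i\Tr(uQ(x)\tau)}.
$$
The sum is over $V\times k^\natural$ modulo $k^\times\cap U$, and $h\in H(\hat k)$. This is a differential form on $Y_V$. The family $\big(|a|^{-1}\theta_a(\tau;\phi,\varphi)\big)_a$ consists of the classical components, at the elements ${\rm diag}(1,a)$, of the similitude theta kernel $\theta(\phi)$ on $\GL_2(\A)$; see \cite{wald} and \cite[Chapters 2 and 4]{yzz}. Changing $U$ only introduces a rational factor.

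Let $\M$ be the space of holomorphic automorphic forms on $\GL_2(\A)$ of parallel weight two. Let $\M_\Q$ consist of those whose components at all ${\rm diag}(1,a)$ have rational Fourier coefficients. By Shimura's theory \cite{shimura}, $\M=\M_\Q\otimes\C$. So ${\rm Aut}(\C)$ acts on $\M$ through the coefficients. This action commutes with that of $\GL_2(\hat k)$, up to conjugation by elements ${\rm diag}(t,1)$ with $t\in\hat\Z^\times$. Two consequences will be used.
\begin{itemize}
\item If the non-constant coefficients of $D\in\M$ are rational, then $D\in\M_\Q$. Indeed, for $\sigma\in{\rm Aut}(\C)$, the form ${}^\sigma D-D$ has constant components and weight two, so it vanishes.
\item Call a holomorphic vector $f\in\pi$ {\it rational} if the Petersson product $\langle D,f\rangle$ lies in $\Q$ for all $D\in\M_\Q$. Such vectors span $\pi\cap\M$. Indeed, $\pi$ has rational Hecke eigenvalues, so the projection onto its vectors of a given principal level commutes with ${\rm Aut}(\C)$.
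\end{itemize}
For rational $f$ we put $\omega(f,\phi)=\langle\theta(\phi),f\rangle$, a closed $n$-form on $Y_V$.

\subsection{Integrals over chains}
Say that a rational $n$-chain $C$ on $Y_V$ is {\it admissible} if $\partial C$ is a rational combination of compact immersed manifolds, along which every $s_x$ with $0\ne x\in V$ has injective derivative at its zeros. Write
$$
\int_C\theta_a(\tau;\phi,\varphi)=\sum_{m\in k}b_C(m,a,y)\,e^{2\pi i\Tr(m\tau)}.
$$

\begin{lemma}\label{lem:limit}
If $C$ is admissible and $m$ is totally positive, then $b_C(m,a,(t,\dots,t))$ tends to a rational number as $t\to\infty$.
\end{lemma}

\begin{proof}
Work on one component $\Gamma\backslash\D$, and group the pairs $(x,u)$ with $uQ(x)=m$ into $\Gamma$-orbits. An orbit with stabilizer $\Gamma_x$ contributes a rational multiple of the integral of $\varphi(x,tu)$ over the preimage of $C$ in $\Gamma_x\backslash\D$. As $C$ is compact and $m$ is fixed, only finitely many simplices, in all these preimages together, meet the zero set of the relevant $s_x$. The total contribution of the others tends to zero by Gaussian decay.

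It remains to consider $\int_{C'}(\sqrt t\,s)^*\Upsilon$, where $\Upsilon$ is the Thom form and $C'$ is a finite rational chain. The section $s$ has finitely many zeros on $\partial C'$, and near them $\partial C'$ agrees with the preimage of $\partial C$. If there are none, the limit is the value of the integral class $s^*[\Upsilon]$ on a relative cycle, and is rational.

In general, choose at each zero a vector outside the hyperplanes ${\rm im}(ds)$ of the sheets of $\partial C'$ through that point. Extend it by a bump function to a section $s'$. For small $\varepsilon>0$, the map $(\delta,r)\mapsto s(\delta)+rs'(\delta)$ on $\partial C'\times[0,\varepsilon]$ vanishes only at the original zeros, with $r=0$. There it is a local diffeomorphism on each sheet. The previous case applies to $s+\varepsilon s'$. By Stokes' theorem, the difference of the two integrals is an integral over $\partial C'\times[0,\varepsilon]$. In the limit each sheet contributes its multiplicity times the Gaussian mass $\pm\frac12$ of a half space.
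\end{proof}

\begin{prop}\label{prop:rigid}
Let $(V_i,\phi_i,C_i)$ be finitely many triples as above, with $C_i$ admissible. Suppose that
$$
\sum_i\int_{\partial C_i}\theta_a(\tau;\phi_i,\psi_v)=0\qquad\text{for all $a$, $\tau$ and $v$.}
$$
Then $\sum_i\int_{C_i}\omega(f,\phi_i)\in\Q$ for every rational $f$. In particular, $\omega(f,\phi)$ has rational periods.
\end{prop}

\begin{proof}
Put $D=\sum_i\int_{C_i}\theta(\phi_i)$. By (\ref{eqn:trans}) and Stokes' theorem, its coefficients $\sum_ib_{C_i}(m,a,y)$ do not depend on $y$. So $D$ is holomorphic, and lies in $\M$ by Koecher's principle. Its non-constant coefficients are rational by Lemma~\ref{lem:limit}. Hence $D\in\M_\Q$, and the sum in question is $\langle D,f\rangle$.
\end{proof}

\subsection{Two examples}
Two kinds of space will occur.

(a) $V$ has discriminant field $F$ and even Clifford algebra $B$. Every $B$ as in Section~\ref{sec:coh} arises in this way. Then $H=(B^\times\times k^\times)/F^\times$, and there is a finite covering $p:Y_V\to Y$. The character $\tilde\eta(b,a)=\eta(a)$ of $H(\A)$ defines a locally constant function on $Y_V$.

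(b) $V$ is similar to a quaternion algebra $B'$. Then $H=(B'^\times\times B'^\times)/k^\times$, and there is a finite covering $p:Y_V\to X\times X$. In this case we put $\tilde\eta=1$ and $H^{\epsilon\epsilon'}=H_X^\epsilon\otimes H_X^{\epsilon'}$.

\begin{prop}\label{prop:lift}
In both cases $\omega(f,\phi)=\tilde\eta\cdot p^*\omega$ with $\omega\in H^{-+}\oplus H^{+-}$. As $f$ and $\phi$ vary, the first components span $H^{-+}$.
\end{prop}

\begin{proof}
The global theta lift of $\pi$ to $H(\A)$ is $\Pi^B\otimes\tilde\eta$ in case (a) and $\pi^{B'}\boxtimes\pi^{B'}$ in case (b). It is nonzero exactly when the transfer exists, and the lifting map is a product of local ones. For (b) this is Shimizu's theorem \cite{shimizu}. For (a) it is the Doi--Naganuma lift \cite{cognet,roberts}; the nonvanishing also follows from the Rallis inner product formula \cite{gqt}, since $L(1,\pi,{\rm Ad}\otimes\eta)\neq0$.

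Thus $\omega(f,\phi)=\tilde\eta\cdot p^*\omega$ for a cuspidal harmonic form $\omega$, which is rational by Proposition~\ref{prop:rigid}. The involution $\iota\iota'$ reverses the orientation of $z_{v_0}$, and so negates $\varphi$. This proves the first assertion.

The forms $\omega$ span, over $\C$, the tensor product of the finite part of the lift with one archimedean class $\gamma$, the image of $\varphi$. At each $v$, the coefficients of $\varphi$ have nonzero projection to the joint harmonics of weight two. These are the harmonic polynomials of degree $2$, $1$ or $0$ in the positive variables. Weight two has minimal degree in $\pi_v$, so $\gamma\ne0$ by \cite{howe}. Finally, $\gamma$ has type $(1,1)$ on $\h\times\h$, while $\iota\gamma$ has type $(2,0)+(0,2)$. So $\gamma$ is not an eigenvector of $\iota$, and both of its components are nonzero.
\end{proof}

\section{Toric cycles and a dihedral representation}\label{sec:toric}

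Fix a genus pair, odd or even, and consider the orthogonal representation
$$
R=\Ind_F^k\chi_1\oplus\Ind_F^k\chi_2
$$
of $G_k={\rm Gal}(\bar k/k)$. By a {\it frame} we mean the four isotropic lines in two orthogonal nondegenerate planes. Two frames are stable under $R$.

The first comes from the $G_F$-stable plane $\chi_1\oplus\chi_2$ and its complement. It exhibits $R$ as $\Ind_K^k\chi$.

The second comes from the two summands. It gives $\Ind_F^k\chi_i=\Ind_{K_i}^k\kappa_i$, where $K_i$ is cut out by the determinant $\eta\cdot\chi_i|_{\A^\times}$, and $\kappa_i$ is a ring class character of order dividing four. The field $K_i$ is complex at every infinite $v\neq v_0$. In the odd case $K_1$ is also complex at $v_0$, and $\Ind\,\chi_1$ is irreducible because $\chi_1$ has different signs at $w$ and $w'$; thus $\kappa_1^2\ne1$. In all other cases $v_0$ splits in $K_i$, and $\kappa_i$ is trivial there.

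The Galois closure of $K/k$ is dihedral of order eight. It contains the quadratic field $M$ cut out by $\det R$, and the reflex quartic field $L^r\supset M$, which comes with a type norm $N_\Phi:K^\times\to(L^r)^\times$. The biquadratic field $L^b=K_1K_2$ also contains $M$. The restriction of $\eta_{L/M}$ to $\A^\times$ is $\eta$ for $L=L^r$, and is trivial for $L=L^b$.

\begin{lemma}\label{lem:rho}
There is a two-dimensional Artin representation
$$
\rho=\Ind_{L^r}^M\mu^r=\Ind_{L^b}^M\mu^b
$$
such that $\mu^r\circ N_\Phi=\chi$, $\mu^r|_{\A^\times}=\eta$, and $\mu^b$ restricts to $\kappa_i^{\pm1}$ on the ideles of $K_i$. It is odd at the places above each infinite $v\ne v_0$. At a real place above $v_0$, complex conjugation acts by a scalar.
\end{lemma}

\begin{proof}
The group $\{(g,g')\in\GL_2(\C)^2:\det g\det g'=1\}\rtimes\Z/2$ acts on $\C^2\otimes\C^2$ and maps onto ${\rm O}_4(\C)$. The kernel is $\C^\times$, on which $\Z/2$ acts by inversion. So the obstruction to lifting $R$ lies in
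$$
H^2(G_k,\C^\times(\det R))=H^3(G_k,\Z(\det R))=\bigoplus_{v\mid\infty}H^3(k_v,\Z(\det R)),
$$
by Tate's theorem \cite[I.4.20]{milne}. A summand is zero if $M$ is real at $v$. This leaves only $v_0$, in the odd case. There complex conjugation acts in $R$ as a reflection, and a reflection lifts to a conjugate of the generator of $\Z/2$. Hence $R$ lifts. In other words, $R$ is the tensor induction of some $\rho$ with $\det\rho|_{\A^\times}=1$.

Isotropic vectors in $\C^2\otimes\C^2$ are pure tensors, so every frame has the form $\{\C e_i\otimes e_j'\}$. If it is stable, then $G_k$ permutes the four lines $\C e_i,\C e'_j$. They form the set of embeddings of $L^r$ for the first frame, and of $L^b$ for the second. Thus $\rho$ is induced from a character $\mu$ of each field.

The map $(z_i,z'_j)\mapsto(z_iz_j')$ of diagonal tori is dual to $N_\Phi$ in the first case, and to the product map $K_1^\times\times K_2^\times\to(L^b)^\times$ in the second. By class field theory, this gives the stated pullbacks of $\mu$. The formula $\det\rho=\eta_{L/M}\cdot\mu|_{\A_M^\times}$ gives $\mu^r|_{\A^\times}=\eta$.

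Let $c,c'$ be the complex conjugations at two real places of $M$ above $v$. If $v\ne v_0$, then $\rho(c)\otimes\rho(c')$ has trace zero and $\det\rho(c)=\det\rho(c')$, so both are odd. If $v=v_0$, the tensor product is the identity, so both are scalar.
\end{proof}

\subsection{The cycles}
From now on $(L,\mu)$ denotes either of the two pairs, and $N=N_{L/M}$. For $\alpha\in M^\natural$, the space
$$
V_\alpha=\big(L,\ \Tr_{M/k}(\alpha Nx)\big)
$$
is of kind (a) if $L=L^r$, and of kind (b) if $L=L^b$. Its group $H$ has the maximal torus $S=\{t\in L^\times:Nt\in k^\times\}$.

In kind (a), $S=(K^\times\times k^\times)/F^\times$ acts through $(b,a)\mapsto a^{-1}N_\Phi(b)$, so $\mu|_S=\chi\tilde\eta$. Every embedding $K\subset B$ arises from some $\alpha$. Indeed, its torus makes $V$ a line over $L$, with $\alpha$ positive wherever $L/M$ is complex over a real place, and the other signs can be changed by a norm. In kind (b), $S=(K_1^\times\times K_2^\times)/k^\times$ acts on $B'$ from the left and the right, and $\mu|_S=\kappa_1^{\pm1}\kappa_2^{\pm1}$.

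Define a cycle on $Y_{V_\alpha}$, with coefficients in $\Q(i)$, by
\begin{equation}\label{eqn:cycle}
\Delta_\alpha=\tilde\eta\cdot p^{-1}(\Delta_\chi)\quad\text{or}\quad\Delta_\alpha=p^{-1}(Z_1\times Z_2).
\end{equation}
Here $Z_i$ is the toric cycle of $(K_i,\kappa_i^{\pm1})$ on $X$. Up to a rational factor, $\Delta_\alpha$ is $S(k)\backslash\F\times S(\hat k)/U_S$ weighted by $\mu$, where $\F=\prod\F_v$ is now an $S(k_\infty)$-orbit in $\D$.

The place $v_0$ looks the same for all $(L,\alpha)$. Namely, $(L_{v_0},\alpha N)$ is isomorphic to $(M_{v_0}^2,x_1x_2)$, with $M_{v_0}=\C$ in the odd case and $\R^2$ in the even case. This identifies the tori, and the flats $\F_{v_0}$ up to orientations. In the even case we use it to transport the operator $J$ from one space to all the others. On each of them it becomes, up to sign, the complex structure of one factor of $\h\times\h$.

In the odd case $\Delta_\alpha$ bounds, by Lemma~\ref{lem:bounds} and Theorem~\ref{thm:curve}(ii). Along each geodesic factor of $\F$, with parameter $r$, the section $s_x$ is proportional to
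\begin{equation}\label{eqn:section}
e^{-r}x_1\mp e^r\bar x_2 .
\end{equation}
The coordinates $x_1,x_2$ are nonzero if $x\in L^\times$, so the zeros are simple. Hence the bounding chains are admissible.

\subsection{The boundary series}
Put $\Xi=\psi_{v_0}$ in the odd case and $\Xi=J\varphi$ in the even case. For $b\in\hat M^\times$ define
$$
W_{\alpha,\phi}(b)=\int\phi\Big(s,\frac b{\alpha Ns}\Big)\mu(s)^{-1}\,ds .
$$
The integral is over those $s\in\hat L^\times$ for which the second argument lies in $\hat k^\times$. They form a coset of $S(\hat k)$ or the empty set. The following unfolding is similar to that for closed toric cycles in \cite{bran2}.

\begin{prop}\label{prop:unfold}
There is a real function $\Psi(\xi,y)$, independent of $L$, $\alpha$ and $\phi$, such that, up to a factor in $\Q^\times$ independent of $a$ and $\tau$,
$$
\int_{\Delta_\alpha}\theta_a(\tau;\phi,\Xi)=\sum_{\xi\in M^\natural}W_{\alpha,\phi}(\xi/a)\,\Psi(\xi,y)\,e^{2\pi i\Tr(\Tr_{M/k}(\xi)\tau)}.
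$$
The coefficients $W_{\alpha,\phi}(\xi/a)$ lie in $\Q$ for $L^r$, and in $\Q(i)$ for $L^b$.
\end{prop}

\begin{proof}
The terms with $x=0$ vanish: $\psi_{v_0}(0,u)=0$, and $J$ kills invariant $2$-forms on $\h\times\h$. The group $S(k)$ acts freely on the other pairs $(x,u)$, and its orbits are the fibres of $(x,u)\mapsto\xi=u\alpha Nx$. Note that $uQ(x)=\Tr_{M/k}\xi$. After unfolding, the orbit of $(x,u)$ has coefficient
\begin{equation}\label{eqn:orbit}
\Big(\int_\F\mu\cdot\Xi(x,yu)\Big)\int_{S(\hat k)}\phi\big(t^{-1}x,\nu(t)u/a\big)\mu(t)\,dt .
\end{equation}
The first integral is a product over the infinite places.

Let $v\ne v_0$. If $V_v$ is definite, the factor is $1$, $\xi$ is positive above $v$, and $\mu_v=1$. Otherwise $L_v=\C\times\R^2$, and $\mu_v$ is the sign of one of the two real coordinates $x_1,x_2$, because $\rho$ is odd. The Thom form is a Gaussian in $e^{-r}x_1-e^rx_2$. Its integral over $r$ is therefore a fixed sign times $\sgn\,x_1$ if $x_1x_2>0$, and is zero otherwise. The two components of $\F_v$ contribute equally, since both the Thom form and $\mu$ change sign. So the factor is a rational constant times $\mu_v(x)$ if $\xi$ is positive above $v$, and is zero if not.

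At $v_0$, the character $\mu$ is trivial on $S(k_{v_0})$. So the factor is an $S(k_{v_0})$-invariant function of $(x,u)$, that is, a function of $\xi$. It can be computed in the common model above. By the last assertion of Lemma~\ref{lem:rho}, $\mu_{v_0}(x)$ is also a function of $\xi$, determined by $\rho$ up to a constant sign. Thus the first integral in (\ref{eqn:orbit}) is a rational constant times $\mu_\infty(x)\Psi(\xi,y)$ for $\xi\in M^\natural$, and is zero otherwise. As $\mu$ is trivial on $L^\times$, the substitution $s=t^{-1}x$ turns $\mu_\infty(x)$ times the second integral into $W_{\alpha,\phi}(\xi/a)$. This also gives the rationality.

It remains to see that every $\xi\in M^\natural$ with $W_{\alpha,\phi}(\xi/a)\neq0$ comes from a pair $(x,u)$. We can write $\xi/\alpha=a'Ns$ with $a'\in\hat k^\times$ and $s\in\A_L^\times$; in particular $\eta_{L/M}(a')=1$. We claim that $a'\in k^\times\nu(S(\A))$. For $L^b$ this holds because $K_1\neq K_2$, so their norm groups together generate the idele class group. For $L^r$ we have $\eta(a')=1$. Since $F$ is the maximal abelian subextension of $K/k$, the norm limitation theorem gives $a'\in k^\times N_{K/k}\A_K^\times$, and the claim follows. Write $a'=u\nu(t)$. Then $u\in k^\natural$, and $\xi/\alpha u$ is everywhere locally a norm from $L$. By Hasse's theorem it is a global norm.
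\end{proof}

\begin{prop}\label{prop:match}
The complex span of the functions $(\xi,a)\mapsto W_{\alpha,\phi}(\xi/a)$ on $M^\natural\times\hat k^\times$, as $\alpha$ and $\phi$ vary, is the same for $L^r$ and $L^b$.
\end{prop}

\begin{proof}
Let $\K$ be the space of functions
$$
W_\Phi(b)=\int_{\hat L^\times}\Phi(s,b/Ns)\,\mu(s)^{-1}d^\times s,\qquad\Phi\in\Sch(\hat L\times\hat M^\times).
$$
It depends only on $\rho$. Up to the factor $|b|^{1/2}$, it is the Kirillov model attached to $\rho^\vee$ in \cite{jl}. Concretely, each local factor consists of the locally constant functions which vanish for large $b$ and have a prescribed kind of germ at $0$. The germ is zero if the local representation is irreducible. Otherwise it is a combination of the two characters in $\rho^\vee$, with a logarithmic term if they coincide. The unramified vector has the local $L$-factor of $\rho^\vee$ as its Mellin transform.

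So it suffices to show that either span is the restriction of $\K$. Let $U_L\subset\ker\mu$ be a compact open subgroup of $\hat L^\times$, acting by $(s,\beta)\mapsto(s's,\beta/Ns')$. Suppose $\Phi$ is $U_L$-invariant and supported on $\beta\in\alpha\hat k^\times N(U_L)$. Then $W_\Phi$ is a nonzero multiple of $W_{\alpha,\phi}$, where $\phi(s,u)=\Phi(s,\alpha u)$. Since $N(U_L)$ is open, every $\phi$ arises in this way for small $U_L$.

Conversely, any $\Phi$ is invariant under some $U_L$, and we may assume it is supported on a single coset $\beta\in\beta_0N(U_L)$. If its restriction is nonzero, say $W_\Phi(\xi/a)\ne0$, then $\beta_0\in(\xi/a)N(\hat L^\times)$. Translating $\Phi$ by $\hat L^\times$ only multiplies $W_\Phi$ by a constant. So we may take $\beta_0=\xi/a$, and we are in the previous situation with $\alpha=\xi$.
\end{proof}

We can now compare the two families of cycles. Let $\Delta$ be the real or the imaginary part of some $\Delta_\alpha$, and let $f$ be rational. Put
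$$
I(\Delta,f,\phi)=
\begin{cases}
\int_C\omega(f,\phi)\in\R/\Q,\quad\partial C=\Delta,&\text{in the odd case;}\\[2pt]
\int_\Delta J\omega(f,\phi)\in\R,&\text{in the even case.}
\end{cases}
$$
Let $I^r$ and $I^b$ be the $\Q$-spans of all these numbers, for $L^r$ and $L^b$ respectively.

\begin{thm}\label{thm:compare}
For every genus pair, $I^r=I^b$.
\end{thm}

\begin{proof}
Replacing $\Delta_\alpha$ by its real or imaginary part has the same effect on the coefficients in Proposition~\ref{prop:unfold}. The coefficient functions for $L^r$ are $\Q$-valued. So by Proposition~\ref{prop:match}, they have the same complex span as the real and imaginary parts of those for $L^b$. Two families of $\Q$-valued functions with the same complex span have the same rational span. Hence, given $(\Delta,\phi)$ for one field, there are $(\Delta_i,\phi_i)$ for the other such that
$$
\int_\Delta\theta_a(\tau;\phi,\Xi)=\sum_i\int_{\Delta_i}\theta_a(\tau;\phi_i,\Xi)\qquad\text{for all }a,\tau.
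$$

In the even case, we take the Petersson product with $f$. In the odd case, the integrals with $\psi_v$ in place of $\Xi$ vanish for $v\neq v_0$, because $\psi_v$ has degree two at $v_0$ while $\F_{v_0}$ has dimension one. So Proposition~\ref{prop:rigid} applies. In both cases $I(\Delta,f,\phi)=\sum_iI(\Delta_i,f,\phi_i)$.
\end{proof}

\section{Algebraicity of Darmon points}\label{sec:main}

In the two theorems below, $F/k$ is a Salem field, $E/k$ is a modular elliptic curve, and $(\chi_1,\chi_2)$ is an odd genus pair with
$$
L(E/F,\chi_2,1)\neq0 .
$$
The quaternion algebra $B/F$ is split at infinity, descends to $k$, and satisfies (\ref{eqn:H}). Taking the product of (\ref{eqn:H}) over all finite places shows that $\Pi\otimes\chi_1$ has root number $-1$. Hence
\begin{equation}\label{eqn:factor}
L'(E/K,\chi,1)=L'(E/K_1,\kappa_1,1)\cdot L(E/K_2,\kappa_2,1),
\end{equation}
and the last factor is $L(E/F,\chi_2,1)$.

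We shall use a theorem of Friedberg and Hoffstein \cite{fh}. Consider the quadratic twists of $\Pi$ with prescribed components at finitely many places, including the infinite and the bad ones. They have a common root number. If it is $1$, infinitely many have nonzero central value. If it is $-1$, infinitely many have nonzero central derivative.

\begin{thm}[The period lattice]\label{thm:lattice}
We have $c(\Pi)=c(E)$ in $\R^\times/\Q^\times$. Thus for $0\neq\omega\in H^{-+}$, the quotient of $\C$ by the periods of $\tilde\omega$ is isogenous to $E(\C)$.
\end{thm}

\begin{proof}
Consider the totally even quadratic characters $\chi_0$ which agree with $\chi_1$ at the bad primes. Fix a good prime of $k$ which splits in $F$, and require also that $\chi_0\chi_2$ be trivial at exactly one of the two primes above it. Then $(\chi_0,\chi_2)$ is an even genus pair, and it satisfies (\ref{eqn:H}) for the same $B$. The local signs of $\chi_0$ and $\chi_1$ differ only at $w$, so $\Pi\otimes\chi_0$ has root number $1$. We may therefore choose $\chi_0$ with $L(E/F,\chi_0,1)\ne0$. We apply Theorem~\ref{thm:compare} to this pair.

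Its cycle on $Y$ is invariant under $\iota$ and $\iota'$, and pairs nontrivially with $H^{++}$ by Theorem~\ref{thm:local}. By Proposition~\ref{prop:lift} and (\ref{eqn:c}), it follows that $c(\Pi)\in I^r$.

On the other side, $Z_1$ and $Z_2$ are combinations of closed geodesics which are invariant under complex conjugation. So $Z_1\times Z_2$ only sees the $(+,+)$-component of $J\omega$. By Proposition~\ref{prop:lift} and Theorem~\ref{thm:curve}(i), this component lies in $c(E)\,H_X^+\otimes H_X^+$. Hence $I^b\subset\Q\,c(E)$.
\end{proof}

By (\ref{eqn:unif}), we may now regard $P_\chi(\omega)$ as an element of $E(\C)\otimes\Q$. Let $F_1\subset\C$ be the quadratic extension of $F$ cut out by $\chi_1$.

\begin{thm}[Algebraicity]\label{thm:main}
{\rm (i)} For every $\omega\in H^{-+}$, the point $P_\chi(\omega)$ lies in $(E(F_1)\otimes\Q)^{\chi_1}$.

{\rm (ii)} It is nonzero for some $\omega$ if and only if $L'(E/K,\chi,1)\neq0$.
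\end{thm}

\begin{proof}
For $P\in E(\C)\otimes\Q$ put $\ell(P)=\int_0^Pe^-\in\R/\Q$ and $P^-=\frac12(P-\bar P)$. Then $\ell(P)=\ell(P^-)$, and $\ell$ is injective on the points with $\bar P=-P$. By Proposition~\ref{prop:signs}, $\lambda$ vanishes on $H^{++}$. So $P_\chi(\omega)$ is the unique point with $\bar P=-P$ and $\ell(P)=\lambda(\omega)$.

We first compute $I^r$. By Proposition~\ref{prop:signs}, only the spaces $V_\alpha$ with even Clifford algebra $B$ contribute, and $\lambda$ kills $H^{+-}$. All embeddings of $K$ in $B$ are conjugate. So (\ref{eqn:cycle}), Proposition~\ref{prop:lift} and Theorem~\ref{thm:compare} give
\begin{equation}\label{eqn:final}
\lambda(H^{-+})=I^r=I^b .
\end{equation}

Next we compute $I^b$. Here $Z_1=\partial C_1$ is a CM divisor, and $Z_1\times Z_2$ bounds $C_1\times Z_2$. The cycle $Z_2$ kills $H_X^-$. By Proposition~\ref{prop:lift} and Theorem~\ref{thm:curve}(i), $I^b$ is spanned by the real and imaginary parts of
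\begin{equation}\label{eqn:product}
\ell\big(g(Z_1)^-\big)\cdot\int_{Z_2}\omega_2\ \in\ (\R/\Q)\otimes\Q(i).
\end{equation}
Here $B'$ runs over the algebras containing $K_1$ and $K_2$, $g$ over $\Hom_k({\rm Jac}\,X,E)\otimes\Q$, and $\omega_2$ over $H_X^+$. The integral lies in $\Q(i)$.

By Theorem~\ref{thm:curve}(ii), $g(Z_1)$ lies in the part of $E(\bar k)\otimes\Q(i)$ which is isotypic for $\Ind\,\kappa_1=\Ind\,\chi_1$. Under $G_F$, this part is the sum of the eigenspaces for $\chi_1$ and its conjugate over $k$. Complex conjugation acts on them by the signs of $\chi_1$ at $w$ and $w'$, that is, by $-1$ and $+1$. So $g(Z_1)^-$ lies in the $\chi_1$-eigenspace. Together with (\ref{eqn:final}), this proves (i).

If some $P_\chi(\omega)$ is nonzero, then so is some $g(Z_1)$. Theorem~\ref{thm:curve}(ii) and (\ref{eqn:factor}) then give $L'(E/K,\chi,1)\neq0$.

Conversely, suppose this derivative is nonzero. At a prime $\mathfrak p$ of $k$, the inductivity of root numbers shows that the algebra attached to $(\pi,K_i,\kappa_i)$ by Theorem~\ref{thm:local} has invariant
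$$
\prod_{\mathfrak P\mid\mathfrak p}\epsilon_{\mathfrak P}(\chi_i).
$$
Since $B$ descends to $k$, we have $\prod_{\mathfrak P\mid\mathfrak p}\epsilon(B_{\mathfrak P})=1$. So by (\ref{eqn:H}) the invariant is the same for $i=1$ and $i=2$. Its product over all $\mathfrak p$ is $(-1)^{d+1}$, because $\Pi\otimes\chi_2$ has root number $1$. Hence there is a global algebra $B'$ with these invariants which is ramified at the $d-1$ infinite places other than $v_0$.

For this $B'$, Theorem~\ref{thm:local} gives $\omega_2$ with $\int_{Z_2}\omega_2\neq0$, and Theorem~\ref{thm:curve}(ii) gives $g$ with $g(Z_1)\neq0$. Complex conjugation on $E(\bar k)$ exchanges the eigenspaces of $\kappa_1$ and $\kappa_1^{-1}$, which are distinct. So $g(Z_1)^-\neq0$. Thus (\ref{eqn:product}) is nonzero, and (ii) follows from (\ref{eqn:final}).
\end{proof}

\begin{cor}\label{cor:many}
Let $F/k$ be a Salem field, and let $E/k$ be a modular elliptic curve with a prime of multiplicative reduction. For infinitely many $K/F$, there is a genus character of $K$ whose Darmon point on the locally symmetric space of $\PGL_2/F$ is, for some $\omega$, an algebraic point of infinite order.
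\end{cor}

\begin{proof}
An unramified quadratic twist changes the local sign at a multiplicative prime. So there is a totally even twist with root number $1$, and by \cite{fh} a totally even $\chi_2$ with $L(E/F,\chi_2,1)\ne0$. Let $\chi_1$ agree with $\chi_2$ at the bad primes, and have signs $(-,+)$ at $(w,w')$. Then (\ref{eqn:H}) holds with $B=M_2(F)$. By \cite{fh}, infinitely many such $\chi_1$ have $L'(E/F,\chi_1,1)\ne0$. Now apply Theorem~\ref{thm:main}.
\end{proof}

\begin{rem}{\rm
If $\Pi\otimes\chi_2$ has root number $-1$, the conjecture places $P_\chi(\omega)$ in the $\chi_2$-eigenspace. The point is then governed by the restriction of $\lambda$ to $H^{++}$. The forms of Proposition~\ref{prop:lift} have no component there, so our method does not reach this case. The restriction to genus characters comes from the second frame in Section~\ref{sec:toric}, which requires $\Ind_K^k\chi$ to be reducible.
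}\end{rem}

\end{document}
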